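\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rt}{\tilde{\mathbb{R}}}
\newcommand{\spin}{\mathfrak{s}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\KQ}{\mathrm{KQ}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\OS}{\Omega^{\mathrm{Spin}}}

\begin{document}

\begin{abstract}
We prove that a closed symplectic four-manifold with torsion first Chern class has mod $2$ first Betti number at most four, and that it is homeomorphic to the $K3$ surface, the Enriques surface or a torus bundle over the torus if and only if its fundamental group is linear. Both results come from the quaternionic index of the family of Dirac operators over the torus of flat connections, and from the way this index varies with the spin structure.
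\end{abstract}

\title{Symplectic Calabi-Yau surfaces and mod $2$ index theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A \textit{symplectic Calabi-Yau surface} is a closed connected symplectic four-manifold $(X,\omega)$ whose first Chern class is torsion. These are the minimal symplectic four-manifolds of Kodaira dimension zero (\cite{Li1}). Up to diffeomorphism, the known examples are
\begin{equation}\label{list}
\text{the $K3$ surface},\qquad\text{the Enriques surface},\qquad\text{orientable $T^2$-bundles over $T^2$},
\end{equation}
and it is a well-known conjecture that there are no others; see \cite{Li1}, \cite{Don} and \cite{FV}. Morgan and Szab\'o \cite{MS} confirmed this up to homeomorphism in the simply connected case. Bauer \cite{Bau} and Li \cite{Li2} then showed that $X$ always has the rational homology of a manifold in (\ref{list}). Explicitly, either
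\begin{equation}\label{BL}
b_1=0\ \text{ and }\ (\chi,\sigma)\in\{(24,-16),(12,-8)\},\qquad\text{or}\qquad 2\leq b_1\leq 4\ \text{ and }\ \chi=\sigma=0.
\end{equation}
From this, Friedl and Vidussi \cite{FV} deduced that for certain residually finite groups, including those of the torus bundles, $X$ is determined up to homeomorphism by $\pi_1(X)$.

\medskip
When $b_1>0$, these results do not bound the torsion in the homology of $X$, and they do not say which groups occur. The conjecture predicts that the inequality $b_1\leq4$ also holds over finite fields (compare \cite{LN}). Our first theorem proves this for the field $\F$ with two elements.

\begin{thm}\label{betti}
Every symplectic Calabi-Yau surface $X$ satisfies
\begin{equation*}
\dim H^1(X;\F)\leq 4.
\end{equation*}
Consequently, the homology groups of $X$ with coefficients in the localization $\Z_{(2)}$ are those of a manifold in $(\ref{list})$.
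\end{thm}

The theorem applies to all finite covers of $X$, and in this form it restricts the fundamental group much more than the rational bound does. We call a group \textit{linear} if it embeds in $\mathrm{GL}_n(K)$ for some $n$ and some field $K$.

\begin{thm}\label{main}
Let $X$ be a symplectic Calabi-Yau surface. Then:
\begin{itemize}
\item every finite-dimensional representation of $\pi_1(X)$, over any field, has virtually solvable image;
\item $X$ is homeomorphic to a manifold in $(\ref{list})$ if and only if $\pi_1(X)$ is linear.
\end{itemize}
\end{thm}

This settles the topological form of the conjecture for linear fundamental groups. We do not prove the full conjecture: the diffeomorphism type is not addressed, and for non-linear groups we have no bound on the odd torsion.

\medskip
Behind both theorems is a formula for the parity of Seiberg-Witten invariants. Let $X$ be a closed connected smooth four-manifold with a spin structure $\s$, and put $b=b_1(X)$. A basis of $H^1(X;\Z)$ determines a map $X\rightarrow T^b$ up to homotopy. A regular fiber $F$ has a framed normal bundle, so $\s$ restricts to it. For $k=0,1,2$ the spin bordism group $\OS_k$ is $\Z$, $\Z/2$, $\Z/2$, and we write $\varepsilon:\OS_k\rightarrow\F$ for the only non-zero homomorphism.

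\begin{prop}\label{formula}
Suppose that $\chi(X)=\sigma(X)=0$ and $2\leq b\leq 4$. If $\spin$ is the spin$^c$ structure induced by $\s$, then
\begin{equation*}
\SW(X,\spin)\equiv\varepsilon[F,\s|_F]\pmod 2,
\end{equation*}
in either chamber when $b^+=1$. As a function of $\s$, this is a polynomial of degree at most $4-b$ on the affine space of all spin structures on $X$.
\end{prop}

For $b=4$ this is the formula found by Ruberman and Strle \cite{RS} for homology tori. The principle that the parity is governed by the index bundle underlies \cite{Bau} and \cite{Li2}, and Baraglia \cite{Bar} has expressed the mod $2$ invariants of arbitrary spin structures through characteristic classes of that bundle. Lemma \ref{parity} below is in substance a special case of these results, and we include a direct proof. What matters here is the comparison between \textit{different} spin structures.

\medskip
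The idea for this comparison comes from Lin's work \cite{Lin} on $\mathrm{Pin}(2)$-monopole Floer homology. He regards the Dirac operators on a three-manifold, parametrized by flat connections, as a class in the quaternionic $K$-theory of a torus with involution. After stably splitting the torus into spheres, he identifies the components that the Chern character misses with differences of Rokhlin invariants. These are spin bordism classes of submanifolds, and hence polynomial in the spin structure. We follow the same route in dimension four to obtain Proposition \ref{formula}. On a symplectic Calabi-Yau surface, Taubes' theorems force the resulting polynomial to be the characteristic function of an affine subspace of dimension $b$. The degree of such a function is the codimension of the subspace, and Theorem \ref{betti} follows.

\medskip
\textit{Plan of the paper.} Section \ref{Ktheory} defines a mod $2$ characteristic number in quaternionic $K$-theory and studies it for families of Dirac operators. Section \ref{SW} relates it to the Seiberg-Witten equations and contains the proofs of Proposition \ref{formula} and Theorem \ref{betti}. Theorem \ref{main} is proved in Section \ref{groups}, and Section \ref{examples} collects examples.

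\vspace{0.5cm}
\section{Quaternionic $K$-theory and a characteristic number}\label{Ktheory}

Throughout this section $b\geq 2$, and cohomology has coefficients in $\F$.

\medskip
\textbf{Quaternionic bundles on tori. }Let $\T=\T^b$ be the torus of flat unitary line bundles on $T^b=\R^b/\Z^b$, with the involution given by conjugation. A \textit{quaternionic bundle} on $\T$ is a complex vector bundle with an antilinear lift $j$ of the involution satisfying $j^2=-1$. As in \cite{Lin}, $\KQ(\T)$ denotes the Grothendieck group of such bundles. The fiber of a quaternionic bundle $E$ over the origin is a vector space over $\HH$, whose dimension we call the rank $\rk E$. We write $\HH^n$ for the trivial bundle of rank $n$. Every quaternionic bundle is a summand of a trivial one.

The group $G=\mathrm{Pin}(2)$ acts on $\T$ through $G/S^1$, and scalar multiplication together with $j$ makes $E$ a $G$-equivariant real vector bundle. It therefore has a mod $2$ Euler class
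\begin{equation*}
e(E)\in H^{4\rk E}_G(\T).
\end{equation*}
Recall that $H^*(BG)=\F[V,Q]/Q^3$. Here $V$ is the Euler class of $\HH$, and $Q$ is that of the sign representation $\Rt$ of $G/S^1$.

If $E\neq0$, then $G$ acts freely on the sphere bundle $S(E)$, and the quotient is a closed manifold of dimension $4\rk E+b-2$. For $\alpha\in H^*_G(\T)$, let $\int_E\alpha\in\F$ be the evaluation of the pullback of $\alpha$ on this manifold. The submanifold $S(E)\subset S(E\oplus E')$ is cut out transversely by an equivariant section of $E'$, so
\begin{equation}\label{stab}
\int_{E\oplus E'}\alpha\, e(E')=\int_E\alpha .
\end{equation}

\begin{defn}
For quaternionic bundles $E_0$ and $E_1$ of the same positive rank, set
\begin{equation*}
\nu([E_0]-[E_1])=\int_{E_0}Q^{b-2}e(E_1).
\end{equation*}
For an arbitrary class $\xi\in\KQ(\T)$, set $\nu(\xi)=\nu(\xi-\rk(\xi)[\HH])$.
\end{defn}
By (\ref{stab}), the integral is unchanged when the same bundle is added to $E_0$ and $E_1$. Hence $\nu$ is well defined.

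\begin{lemma}\label{additive}
The map $\nu:\KQ(\T^b)\rightarrow\F$ is a homomorphism. It vanishes on classes pulled back by a coordinate projection $\T^b\rightarrow\T^{b-1}$.
\end{lemma}
\begin{proof}
On the $i$th circle factor of $\T$, the origin is dual to a $G/S^1$-equivariant class $y_i$ of degree one. The products $y_I=\prod_{i\in I}y_i$, for $I\subset\{1,\dots,b\}$, restrict to a basis of $H^*(\T)$. By the Leray-Hirsch theorem they form a basis of $H^*_{G/S^1}(\T)$ over $\F[Q]$, and a basis of $H^*_G(\T)$ over $H^*(BG)$. Let $A$ be the image of the former ring in the latter. It has basis $Q^iy_I$ with $0\leq i\leq2$, so
\begin{equation*}
H^*_G(\T)=A[V],\qquad A^k=0\ \text{ for }k>b+2.
\end{equation*}
If $E$ has rank $n$, there is thus a unique expression
\begin{equation*}
e(E)=V^n+a_1(E)V^{n-1}+\dots+a_n(E),\qquad a_i(E)\in A^{4i},
\end{equation*}
the leading coefficient being found by restriction to the origin. Euler classes are multiplicative, so $a_1$ is additive.

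Any class of rank zero has the form $[\HH^n]-[E]$ with $n\geq1$. The class $V^n=e(\HH^n)$ vanishes on $S(\HH^n)$, and $Q^{b-2}a_i(E)=0$ for $i\geq2$ because its degree exceeds $b+2$. Using (\ref{stab}), we get
\begin{equation*}
\nu([\HH^n]-[E])=\int_{\HH^n}Q^{b-2}a_1(E)V^{n-1}=\int_{\HH}Q^{b-2}a_1(E),
\end{equation*}
which proves the first claim.

Now suppose that $E_0$ and $E_1$ are pulled back from bundles $E_0'$ and $E_1'$ on $\T^{b-1}$. Then the top degree class $Q^{b-2}e(E_1)$ on $S(E_0)/G$ is pulled back from $S(E_0')/G$. The latter manifold has smaller dimension, so the class is zero.
\end{proof}

\medskip
\textbf{Families of Dirac operators. }Let $(X,\s)$ be a closed spin four-manifold with a smooth map $f:X\rightarrow T^b$. Twisting the chiral Dirac operator by the pullbacks of flat line bundles gives a family $\{D^+_\theta\}_{\theta\in\T}$. The quaternionic structure on spinors intertwines $D^+_\theta$ and $D^+_{\bar\theta}$, so the family has an index in $\KQ(\T)$. This index is a bordism invariant, and defines a homomorphism
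\begin{equation*}
\ind:\OS_4(T^b)\rightarrow\KQ(\T^b).
\end{equation*}
This is a standard consequence of the real index theorem for families \cite{AS}. Under the identification of $\KQ(\T^b)$ with $\mathrm{KO}_4$ of the real group $C^*$-algebra of $\Z^b$, it is the index homomorphism of \cite{Ros}.

\begin{lemma}\label{fiber}
There is a homomorphism $\varepsilon_b:\OS_{4-b}\rightarrow\F$ such that
\begin{equation*}
\nu(\ind[X,\s,f])=\varepsilon_b[F,\s|_F]
\end{equation*}
for all $(X,\s,f)$, where $F$ is a regular fiber of $f$.
\end{lemma}
\begin{proof}
For $I\subset\{1,\dots,b\}$, project $T^b$ onto the corresponding coordinate torus $T^I$ and collapse the latter onto its top cell. These maps split $T^b$ stably into spheres, and give an isomorphism
\begin{equation*}
\OS_4(T^b)\cong\bigoplus_I\OS_{4-|I|}.
\end{equation*}
The $I$th component of $[X,\s,f]$ is the class of a regular fiber of the composite $X\rightarrow T^I$. The inclusion of a coordinate subtorus $T^J$ has as its image the sum of the terms with $I\subset J$.

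If $f$ takes values in a coordinate subtorus $T^{b-1}$, then its family of operators is pulled back from $\T^{b-1}$. By Lemma \ref{additive}, the homomorphism $\nu\circ\ind$ therefore vanishes on all the summands with $|I|<b$. So it factors through the remaining component, which is $[F,\s|_F]$.
\end{proof}

\vspace{0.5cm}
\section{Applications to Seiberg-Witten theory}\label{SW}

\textbf{The parity of the invariant. }Let $(X,\s)$ be a closed connected spin four-manifold with $\chi=\sigma=0$ and $b=b_1(X)\geq2$, and let $f:X\rightarrow T^b$ be given by a basis of $H^1(X;\Z)$. Then $b^+=b-1$, the index $\ind[X,\s,f]$ has rank zero, and the moduli space for the induced spin$^c$ structure $\spin$ has expected dimension zero. The torus $\T$ parametrizes the gauge classes of flat spin$^c$ connections, with the spin connection as origin.

We use the finite-dimensional approximation of the Seiberg-Witten map (\cite{Fur}, \cite{BF}; see \cite{Bau} and \cite{Li2} for the $G$-equivariant version over $\T$). It provides non-zero quaternionic bundles $E_0,E_1$ with $[E_0]-[E_1]=\ind[X,\s,f]$, a closed disk bundle $B\subset E_0\oplus\Rt^m$, and a $G$-equivariant map over $\T$
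\begin{equation*}
\Phi:B\rightarrow E_1\oplus\Rt^m\oplus H^+,
\end{equation*}
where $H^+\cong\Rt^{b-1}$ is the space of self-dual harmonic forms. These have the following properties:
\begin{itemize}
\item $\Phi$ has no zeros on $\partial B$, and $\Phi(0,a)=(0,a,0)$;
\item for small non-zero $\eta\in H^+$, the section induced by $\Phi-\eta$ on $\{(v,a)\in B: v\neq0\}/S^1$ has compact zero set, and its relative Euler number is $\SW(X,\spin)$.
\end{itemize}
When $b^+=1$, the two chambers correspond to the two components of $H^+\setminus\{0\}$.

\begin{lemma}\label{parity}
In any chamber, $\SW(X,\spin)\equiv\nu(\ind[X,\s,f])$ modulo $2$.
\end{lemma}
\begin{proof}
Choose $\eta$ in the given chamber, so small that $|\Phi|>|\eta|$ on $\partial B$. Regard $[-1,1]$ as a subset of $\Rt$. For small $\delta>0$, consider
\begin{equation*}
N=\{(v,a,t)\in B\times[-1,1]:|v|\geq\delta\},\qquad \Psi(v,a,t)=\Phi(v,a)-t\eta.
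\end{equation*}
The action of $G$ on $N$ is free and $\Psi$ is equivariant. Thus $\Psi$ is a section of a vector bundle over the compact manifold with corners $N/G$, of rank $\dim (N/G)-1$. The mod $2$ Euler number of this bundle on the boundary of $N/G$ is zero. We compute it face by face.

There are no zeros on the face lying in $\partial B\times[-1,1]$. The faces $t=1$ and $t=-1$ are exchanged by $j$, so their image in $N/G$ is the quotient of the face $t=1$ by $S^1$. For small $\delta$, the map $\Phi-\eta$ has no zeros with $|v|\leq\delta$. This face therefore contributes $\SW(X,\spin)$.

The last face, $|v|=\delta$, is a bundle over $S(E_0)/G$ whose fiber is a disk with coordinates $(a,t)$. As $\delta\rightarrow0$, the difference on this face between $\Psi$ and
\begin{equation*}
\Psi_0(v,a,t)=(0,a,-t\eta)
\end{equation*}
tends uniformly to zero, while $\Psi_0$ stays bounded away from zero on the boundary of the face. Hence the two sections have the same relative Euler number. Now $\Psi_0$ defines the Thom class in the summand $\Rt^m\oplus\R\eta$, and vanishes in the complementary summand $E_1\oplus\Rt^{b-2}$. So the contribution of this face is $\int_{E_0}Q^{b-2}e(E_1)$, as required.
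\end{proof}

We will need two theorems of Taubes (\cite{Tau1}, \cite{Tau2}) about a closed symplectic four-manifold $(X,\omega)$ and its canonical spin$^c$ structure $\spin_\omega$. When $b^+=1$, they hold in the chamber determined by $\omega$.
\begin{itemize}
\item[(T1)] $\SW(X,\spin_\omega)=\pm1$.
\item[(T2)] If $h\in H^2(X;\Z)$ is non-zero and $\SW(X,\spin_\omega+h)\neq0$, then $h\cdot[\omega]>0$.
\end{itemize}
In particular, $\SW(X,\spin_\omega+h)=0$ for every non-zero torsion class $h$.

\begin{proof}[Proof of Proposition \ref{formula}]
By Lemmas \ref{fiber} and \ref{parity}, the formula holds with $\varepsilon_b$ in place of $\varepsilon$. To see that $\varepsilon_b\neq0$, it suffices to find one example with odd invariant for each $b$.

For $M\in \mathrm{SL}_2(\Z)$, let $X_M$ be the product of a circle with the mapping torus of $M$ acting on $T^2$. This is a torus bundle over the torus, and the sum of the area forms of base and fiber is symplectic. The vertical tangent bundle is pulled back from an oriented plane bundle over a circle, so $c_1=0$ and $\spin_\omega$ is induced by a spin structure. Its invariant is odd by (T1). Since
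\begin{equation*}
H_1(X_M;\Z)=\Z^2\oplus\mathrm{coker}(M-I),
\end{equation*}
the matrices $I$, $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $-I$ give $b=4$, $3$ and $2$. Hence $\varepsilon_b=\varepsilon$.

It remains to bound the degree. Keep $F$ fixed, and replace $\s$ by $\s+x$ with $x\in H^1(X;\F)$. If $b=4$, then $F$ is a finite set and $\varepsilon$ does not change. If $b=3$, then $F$ is a union of circles and $\varepsilon$ changes by $\langle x,[F]\rangle$, which is linear in $x$. If $b=2$, then $\varepsilon$ is the Arf invariant of the quadratic form $q$ on $H_1(F;\F)$ associated with $\s|_F$. It changes by $q(\mathrm{PD}(x|_F))$, which is quadratic in $x$ (\cite{Ati}, \cite{Joh}).
\end{proof}

\medskip
\textbf{The mod $2$ Betti number. }The next fact is known (compare \cite{Li1}); we recall the short argument.

\begin{lemma}\label{c1}
A symplectic Calabi-Yau surface with $b_1>0$ has $c_1=0$. In particular, $\spin_\omega$ is induced by a spin structure.
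\end{lemma}
\begin{proof}
If $b^+=1$, then $b_1=2$ by (\ref{BL}). By \cite{LL}, the wall-crossing number of a spin$^c$ structure $\spin$ is then $\pm\frac12\langle c_1(\spin)x_1x_2,[X]\rangle$, where $x_1,x_2$ is a basis of $H^1(X;\Z)$. This vanishes when $c_1(\spin)$ is torsion. So for any value of $b^+$, conjugation symmetry and (T1) show that $\bar\spin_\omega=\spin_\omega-c_1$ has invariant $\pm1$. By (T2), $c_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{betti}]
A finite cover of $X$ is again a symplectic Calabi-Yau surface. Suppose first that $b_1(X)=0$. By (\ref{BL}), every connected finite cover has degree at most $24/\chi(X)$. So $H_1(X;\Z)=0$ when $\chi=24$. When $\chi=12$, the group $H_1(X;\Z)$ has order at most two. It cannot vanish, for then $c_1=0$ and $X$ would be spin of signature $-8$, against Rokhlin's theorem. Hence $X$ has the integral homology of the $K3$ or the Enriques surface.

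Suppose now that $b=b_1(X)>0$, and put $d=\dim H^1(X;\F)$. By Lemma \ref{c1}, the spin structures on $X$ form an affine space of dimension $d$, and the subset $\mathcal{S}$ of those inducing $\spin_\omega$ is not empty. The spin$^c$ structures induced by $\s$ and $\s+x$ differ by the Bockstein of $x$. This is a torsion class, and it vanishes exactly when $x$ has an integral lift. Thus $\mathcal{S}$ is an affine subspace of dimension $b$, and by (T1) and (T2) the function in Proposition \ref{formula} is the characteristic function of $\mathcal{S}$.

Choose affine coordinates in which $\mathcal{S}$ is given by $\lambda_1=\dots=\lambda_{d-b}=0$. Its characteristic function is
\begin{equation*}
(1+\lambda_1)\cdots(1+\lambda_{d-b}).
\end{equation*}
The square-free monomials form a basis of the functions on $\F^d$, so this function has degree exactly $d-b$. Proposition \ref{formula} gives $d-b\leq4-b$, that is, $d\leq4$.

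As $b\geq2$, it follows that
\begin{equation*}
H_1(X;\Z_{(2)})\cong(\Z^2\oplus\Z/m\oplus\Z/n)\otimes\Z_{(2)}
\end{equation*}
for some integers $m,n\geq0$. All these groups are realized by orientable torus bundles over the torus, see Section \ref{examples}. The other homology groups are determined by Poincar\'e duality and $\chi=0$.
\end{proof}

\vspace{0.5cm}
\section{Fundamental groups}\label{groups}

For a finitely generated group $H$ and a prime $p$, write $d_p(H)=\dim H^1(H;\Z/p)$. If $H$ is a finite $p$-group, this is its minimal number of generators. Theorem \ref{betti} says that $d_2(H)\leq4$ for every finite index subgroup $H$ of the fundamental group of a symplectic Calabi-Yau surface.

\medskip
\textbf{Finite and linear quotients. }Information at the prime $2$ is especially useful because of the odd order theorem. The argument below goes back to Lubotzky and Mann \cite{LM}.

\begin{lemma}\label{solvable}
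Let $\pi$ be a finitely generated group such that $d_2$ is bounded on its finite index subgroups. Then $\pi$ has a finite index subgroup all of whose finite quotients are solvable. Moreover, every finite-dimensional representation of $\pi$ has virtually solvable image.
\end{lemma}
\begin{proof}
Choose a finite index subgroup $H$ with $d_2(H)$ maximal. To show that a finite quotient $\Gamma$ of $H$ is solvable, we may replace it by a larger finite quotient and assume $d_2(\Gamma)=d_2(H)$. Let $P\subset\Gamma$ be a Sylow $2$-subgroup, with preimage $H_P\subset H$. The restriction $H^1(\Gamma;\F)\rightarrow H^1(P;\F)$ is injective, so
\begin{equation*}
d_2(H)=d_2(\Gamma)\leq d_2(P)\leq d_2(H_P)\leq d_2(H).
\end{equation*}
The restriction is therefore an isomorphism. By Tate's theorem \cite{Tat}, this implies that $\Gamma$ has a normal subgroup of odd order with quotient $P$. Groups of odd order are solvable (\cite{FT}), hence so is $\Gamma$.

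Now consider a representation of $\pi$ of dimension $n$. The image of $H$ lies in $\mathrm{GL}_n(R)$ for a finitely generated integral domain $R$. The maximal ideals $\mathfrak m$ of $R$ have finite residue fields and zero intersection. So the image of $H$ embeds in the product of its images in the finite groups $\mathrm{GL}_n(R/\mathfrak m)$, all of which are solvable. By a theorem of Zassenhaus, the derived length of a solvable subgroup of $\mathrm{GL}_n$ over a field is bounded in terms of $n$ alone (see \cite{Weh}, Chapter 3). Hence the image of $H$ is solvable.
\end{proof}

Once the group is known to be virtually solvable, the other primes are controlled by the Euler characteristic.

\begin{lemma}\label{GS}
Let $X$ be a closed oriented four-manifold with $\chi(X)=0$ and virtually solvable fundamental group. Then $d_p(H)\leq6$ for every prime $p$ and every finite index subgroup $H\subset\pi_1(X)$.
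\end{lemma}
\begin{proof}
Let $X'$ be the cover corresponding to $H$, and put $d=d_p(H)$. The pro-$p$ completion $\hat H$ is solvable. A minimal presentation of it has $d$ generators and $r$ relations, where
\begin{equation*}
r=\dim H^2(\hat H;\Z/p)\leq\dim H^2(H;\Z/p)\leq\dim H^2(X';\Z/p)=2d-2.
\end{equation*}
Wilson \cite{Wil} proved that solvable pro-$p$ groups with $d\geq2$ satisfy the Golod-Shafarevich inequality $r\geq d^2/4$. This forces $d\leq6$.
\end{proof}

\medskip
\textbf{The homeomorphism type. }The manifold $T^2\times S^2$ and all its finite covers satisfy both (\ref{BL}) and the inequality of Theorem \ref{betti}. To exclude its homeomorphism type we appeal to Proposition \ref{formula} a second time.

\begin{lemma}\label{Z2}
No symplectic Calabi-Yau surface has fundamental group $\Z^2$.
\end{lemma}
\begin{proof}
Such a manifold $X$ would be spin with $\chi=0$. A closed orientable four-manifold with fundamental group $\Z^2$ and $\chi=0$ is homeomorphic to an $S^2$-bundle over $T^2$ (\cite{Hil2}, Chapters 5 and 6; see also \cite{HKT}). Being spin, $X$ is homeomorphic to $T^2\times S^2$. By \cite{Gom}, homeomorphic closed orientable smooth four-manifolds become diffeomorphic after connected sum with enough copies of $S^2\times S^2$.

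These sums can be formed away from the fiber $F$, so they do not affect $[F,\s|_F]$. On $T^2\times S^2$ we can take $F$ to be a sphere, whichever basis of $H^1$ is used. Thus $[F,\s|_F]=0$ for every spin structure on $X$. By Proposition \ref{formula} and Lemma \ref{c1}, $\SW(X,\spin_\omega)$ is even, which contradicts (T1).
\end{proof}

The passage from the group to the manifold now proceeds through asphericity and topological rigidity, as in \cite{FV}.

\begin{prop}\label{rigid}
Let $X$ be a symplectic Calabi-Yau surface with $b_1>0$ and residually finite fundamental group $\pi$. Suppose there is a constant $C$ such that $d_p(H)\leq C$ for all primes $p$ and all finite index subgroups $H\subset\pi$. Then $X$ is homeomorphic to a torus bundle over the torus.
\end{prop}
\begin{proof}
Every $p$-subgroup of a finite quotient of $\pi$ is the image of a finite index subgroup, so it is generated by $C$ elements. A finite group whose Sylow subgroups are generated by $C$ elements is generated by $C+1$ elements (\cite{Gur}, \cite{Luc}). Hence all subgroups of all finite quotients of $\pi$ are generated by $C+1$ elements; one says that $\pi$ has finite upper rank. Mann and Segal \cite{MaS} proved that a finitely generated residually finite group of finite upper rank is virtually solvable of finite rank. A finitely generated solvable group of finite rank is minimax, and a residually finite solvable minimax group is virtually torsion-free (see \cite{LR}). So $\pi$ is virtually solvable and virtually torsion-free.

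We next use a theorem of Hillman \cite{Hil1}. If a closed four-manifold has $\chi=0$, and its fundamental group $\pi$ is elementary amenable and virtually torsion-free, then one of the following holds:
\begin{enumerate}
\item $\pi$ has two ends;
\item a finite index subgroup $H$ is an extension $1\rightarrow L\rightarrow H\rightarrow\Z\rightarrow1$ with $L\subset\Q$;
\item the manifold is aspherical, and $\pi$ is virtually poly-$\Z$ of Hirsch length four.
\end{enumerate}
Every finite index subgroup of our group has $b_1\geq2$, which rules out (1). In case (2), a generator of $\Z$ acts on $L$ as multiplication by a rational number. The inequality $b_1(H)\geq2$ forces $L$ to be non-zero and this number to be $1$. As $H$ is finitely generated, $H\cong\Z^2$, and this is excluded by Lemma \ref{Z2}.

So (3) holds, and in particular $\pi$ is torsion-free. The kernel $L$ of a surjection $\pi\rightarrow\Z^2$ is torsion-free and virtually poly-$\Z$ of Hirsch length two. It is therefore the fundamental group of the torus or of the Klein bottle. The Hochschild-Serre spectral sequence gives
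\begin{equation*}
\Q=H^4(\pi;\Q)=H^2(\Z^2;H^2(L;\Q)),
\end{equation*}
so $L\cong\Z^2$. Every extension of $\Z^2$ by $\Z^2$ is the fundamental group of a torus bundle over the torus, and $X$ is homotopy equivalent to this bundle. Finally, homotopy equivalent closed aspherical four-manifolds with polycyclic fundamental group are homeomorphic (\cite{FQ}, Section 11.5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first statement follows from Theorem \ref{betti} and Lemma \ref{solvable}. The fundamental groups of the manifolds in (\ref{list}) are polycyclic, hence linear (see \cite{Weh}).

Conversely, suppose that $\pi=\pi_1(X)$ is linear. Then it is virtually solvable by the first statement, and residually finite by Malcev's theorem. If $b_1>0$, we conclude by Lemma \ref{GS} and Proposition \ref{rigid}.

The case $b_1=0$ only needs earlier results. As we saw in the proof of Theorem \ref{betti}, the finite quotients of $\pi$ have order at most $24/\chi$, and $H_1(X;\Z)=\Z/2$ if $\chi=12$. So $\pi$ is trivial if $\chi=24$, and is $\Z/2$ if $\chi=12$. The intersection form is even, because $w_2$ is the reduction of a torsion class. It is also indefinite, so it is determined by $\chi$ and $\sigma$. In the first case $X$ is homeomorphic to $K3$ by Freedman's theorem (\cite{FQ}). In the second case $X$ is not spin but its universal cover is, just as for the Enriques surface. Hambleton and Kreck \cite{HK} showed that closed oriented four-manifolds with a given finite cyclic fundamental group are classified by this $w_2$-type, the intersection form and the Kirby-Siebenmann invariant. Hence $X$ is homeomorphic to the Enriques surface.
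\end{proof}

\vspace{0.5cm}
\section{Examples}\label{examples}

\textbf{Torus bundles. }For integers $m,n\geq0$, let $N_{m,n}$ be the mapping torus of the automorphism of $T^3$ given by
\begin{equation*}
\begin{pmatrix}1&m&0\\0&1&n\\0&0&1\end{pmatrix}.
\end{equation*}
The third coordinate of $T^3$ is preserved, so $N_{m,n}$ is an orientable torus bundle over the torus, and
\begin{equation*}
H_1(N_{m,n};\Z)=\Z^2\oplus\Z/m\oplus\Z/n.
\end{equation*}
It is a nilmanifold, with an invariant coframe $\alpha,\beta,\gamma,\delta$ in which $\alpha$ and $\beta$ are closed, $d\gamma$ is a multiple of $\alpha\wedge\beta$, and $d\delta$ is divisible by $\alpha$. The form $\alpha\wedge\delta+\beta\wedge\gamma$ is then symplectic with $c_1=0$. So Theorem \ref{betti} is sharp for each of $b_1=2,3,4$, and every $2$-primary torsion group that it allows does occur.

The polynomial of Proposition \ref{formula} is easy to see on the manifolds $X_M$. For $M=-I$, the fiber $F$ is a torus and all four of its spin structures extend to $X_M$. Exactly one of them has Arf invariant $1$, and the polynomial is $(1+\lambda_1)(1+\lambda_2)$. For $M=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, the fiber is a circle generating the torsion subgroup $\Z/2$ of $H_1$, and the polynomial is $1+\lambda_1$.

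\medskip
\textbf{Zero surgeries. }Let $Y$ be the zero surgery on a knot $K\subset S^3$, and let $X=S^1\times Y$. Here $b=2$ and $F$ is a capped Seifert surface. Proposition \ref{formula} says that the invariant of the torsion spin$^c$ structure is congruent to $\mathrm{Arf}(K)$. This is also the difference of the two Rokhlin invariants of $Y$, which by \cite{Lin} is the class of its Dirac family in $\KQ^1(\T^1)=\Z/2$. The Chern character of the index vanishes for every $K$, so the quaternionic structure is needed to detect the parity.

\medskip
\textbf{Other classes of groups. }Let $\pi$ be the fundamental group of a symplectic Calabi-Yau surface $X$. By Theorem \ref{betti}, no finite quotient of $\pi$ contains $(\Z/2)^5$. For instance, $\pi$ does not surject onto the alternating group $A_n$ for $n\geq12$. By Theorem \ref{main}, it does not surject onto $\mathrm{SL}_3(\Z)$ either. Such quotients produce no growth of rational Betti numbers in finite covers, which is what (\ref{BL}) restricts.

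Suppose next that a finite index subgroup $H\subset\pi$ is residually a finite $2$-group, as happens when it is residually torsion-free nilpotent. By Theorem \ref{betti}, every open subgroup of the pro-$2$ completion of $H$ is generated by four elements. The completion thus has finite rank, and is linear over $\Q_2$ (\cite{DDMS}, Chapter 7). Hence $\pi$ is linear, and $X$ is homeomorphic to a manifold in (\ref{list}).

Finally, Proposition \ref{rigid} shows that an analogue of Theorem \ref{betti} at the odd primes, with any uniform constant in place of four, would extend the classification to all residually finite groups. Our argument relies on a symmetry of order two, and does not give such a bound.

\vspace{0.5cm}
\end{document}
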